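\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bV}{\mathbf V}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
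\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\wt}{wt}

\title[Generic spectral determination without symmetry]{Generic Spectral
Determination of Semiclassical Schr\"odinger Operators without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a potential in $n$ variables with a nondegenerate well and
rationally independent harmonic frequencies. We prove that the first $2^n+1$
layers of the quantum Birkhoff normal form (QBNF) determine the Taylor series
of $V$ up to coordinate reflections, provided that a finite jet of $V$ avoids a
proper algebraic subset. No symmetry is assumed, and for $n\ge2$ the number of
layers is optimal. Hence an open dense set of real analytic wells with a given
nonresonant Hessian is determined up to isometry by the semiclassical spectrum.
The Taylor series that the full QBNF fails to determine form a set of infinite
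codimension. For $n\ge3$ this set is nonempty: we exhibit non-isometric
nonresonant analytic wells, defined on convex domains, that are isospectral for
every $\hbar>0$.
\end{abstract}

\maketitle

\section{Introduction}

The inverse spectral problem, made popular by Kac's question about drums
\cite{Kac66}, asks how much of an operator is encoded in its eigenvalues. In
the analytic category there is a local strategy. One attaches spectral
invariants to a single nondegenerate orbit and solves for the Taylor
coefficients of the unknown. In more than one degree of freedom this strategy
has relied on symmetry. For example, Zelditch's theorem on analytic plane
domains \cite{Zel09} requires an involution that reverses a bouncing-ball orbit.

Here the operator is $-\frac{\hbar^2}{2}\Delta+V$, the orbit is the equilibrium
at the bottom of a well, and the data are the low-lying eigenvalues as
$\hbar\to0$. If the harmonic frequencies are rationally independent, these data
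are equivalent to the quantum Birkhoff normal form \cite{GPU07,CdV09}. The
question is then whether the QBNF determines the Taylor series of $V$. For
potentials that are merely smooth, the semiclassical spectrum need not determine
$V$ itself \cite{GH12,West23}.

In dimension one, Colin de Verdi\`ere and Guillemin \cite{CdVG11} recovered the
Taylor series from the terms of order $\hbar^0$ and $\hbar^2$, assuming
$V'''(0)\ne0$. They asked whether this extends to higher dimensions. They
expected that it does not, since in degree four the unknowns already outnumber
the invariants, but they noted that higher terms of the QBNF might supply more
information.

The results obtained since then in dimension $n\ge2$ assume symmetry.
Guillemin--Uribe \cite{GU07} had treated potentials that are even in every
variable, and Hezari \cite{Hez09} treated those of the form
$f(x_1^2,\dots,x_n^2)+x_n^3g(x_1^2,\dots,x_n^2)$. For $n=2$ and a single
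reflection, Guillemin--Uribe \cite{GU11} needed a further symmetry along the
axis, and Wang \cite{Wang26} needed an infinite sequence of Taylor coefficients
to be prescribed. The closest work is that of Wei \cite{Wei26}, also for $n=2$
and one reflection. It shows that three layers of the QBNF determine the Taylor
series within the symmetric class, when the ten-jet lies in a dense $G_\delta$
set.

We remove both the symmetry and the restriction on the dimension, and we find
the optimal number of layers. We also show that for $n\ge3$ a genericity
assumption is unavoidable.

\subsection{Statement of the main results}

Fix $v_1,\dots,v_n>0$, linearly independent over $\Q$. If a potential has
quadratic part $\frac12\sum v_j^2q_j^2$, the canonical dilation
$x_j=\sqrt{v_j}\,q_j$ brings its Hamiltonian to the form
\begin{equation}\label{eq:H}
 H_V=H_2+V,\qquad H_2=\frac12\sum_j v_j\Omega_j,\qquad
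 \Omega_j=x_j^2+\xi_j^2,\qquad V=\sum_{|\alpha|\ge3}a_\alpha x^\alpha .
\end{equation}
Thus $V$ denotes the anharmonic part. Let $\cV$ be the space of such real formal
series. We write $V_m$ for the part of degree $m$, and $J_K$ for the space of
jets $j^KV=V_3+\dots+V_K$. The QBNF of $H_V$ is a formal series
\[
 \cB(V)=H_2+\sum_{r\ge0}\hbar^{2r}B^{[2r]}(V)(\Omega_1,\dots,\Omega_n),
\]
and $B^{[0]},B^{[2]},\dots$ are its \emph{layers}. The group $G=\{\pm1\}^n$ acts
by $(\epsilon V)(x)=V(\epsilon_1x_1,\dots,\epsilon_nx_n)$ and preserves $\cB$.
So the most that can be determined is the orbit $GV$.

\begin{theorem}\label{thm:main}
There are an integer $K$ and a nonzero polynomial $\Delta$ on $J_K$, depending
only on $v$, such that for all $V,W\in\cV$ with $\Delta(j^KV)\ne0$,
\[
 B^{[2r]}(W)=B^{[2r]}(V)\quad(0\le r\le2^n)
 \qquad\Longrightarrow\qquad W\in GV .
\]
For $n\ge2$, the range of $r$ cannot be shortened to $0\le r<2^n$.
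\end{theorem}

Each reflection symmetry halves the upper limit for $r$. For a subgroup
$\Gamma\subset G$, let $\cV^\Gamma$ and $J_K^\Gamma$ be the spaces of invariant
series and jets. Let $\Gamma_p$ be the group of sign changes of
$x_{p+1},\dots,x_n$. Theorem~\ref{thm:main} is the case $p=n$ of the following
statement.

\begin{theorem}\label{thm:sym}
Let $1\le p\le n$ and $\Gamma=\Gamma_p$.
\begin{enumerate}
\item[(a)] There are $K$ and a nonzero polynomial $\Delta$ on $J_K^\Gamma$ with
the following property. If $V,W\in\cV^\Gamma$, $\Delta(j^KV)\ne0$, and
$B^{[2r]}(W)=B^{[2r]}(V)$ for $0\le r\le2^p$, then $W\in GV$.
\item[(b)] Let $n\ge2$, and let $V\in\cV^\Gamma$ have nonzero coefficients at
$x_1^3,\dots,x_p^3$. For every $M$ there is $W\in\cV^\Gamma\setminus GV$ with
$j^MW=j^MV$ and $B^{[2r]}(W)=B^{[2r]}(V)$ for $0\le r<2^p$.
\end{enumerate}
\end{theorem}

The case $n=2$, $p=1$ is the setting of \cite{Wei26}. There, part (a) replaces
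the dense $G_\delta$ set by a Zariski open one, and part (b) is the defect found
in \cite[Section~3]{Wei26}. Unlike \cite{Wei26}, we give no numerical value for
$K$ and no explicit reconstruction formulas.

With all layers available, the exceptional set is much smaller than a
hypersurface. In the symmetric classes, the competitor $W$ can also be freed from
the symmetry assumption.

\begin{theorem}\label{thm:codim}
Let $\Gamma$ be any subgroup of $G$.
\begin{enumerate}
\item[(a)] Let $\Sigma$ be the set of $V\in\cV^\Gamma$ such that
$\cB(W)=\cB(V)$ for some $W\in\cV^\Gamma\setminus GV$. The codimension in
$J_K^\Gamma$ of the Zariski closure of $j^K\Sigma$ tends to infinity with $K$.
\item[(b)] Let $V\in\cV^\Gamma$, and suppose that its coefficients at the
$\Gamma$-invariant monomials are algebraically independent over $\Q(v)$. Then
every $W\in\cV$, symmetric or not, with the same first $2^n+1$ layers as $V$
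belongs to $GV$.
\end{enumerate}
\end{theorem}

The hypothesis of (b) holds on a dense $G_\delta$ subset of $\cV^\Gamma$ in the
topology of coefficientwise convergence.

We turn to spectra. A \emph{well} is a smooth function $\sV\ge0$ on a connected
open subset of $\R^n$ that vanishes at exactly one point, has positive definite
Hessian there, and has a compact sublevel set $\{\sV\le\varepsilon\}$ for some
$\varepsilon>0$. Let $E_N(\hbar)$ be the $N$-th eigenvalue of the Friedrichs
extension of $-\frac{\hbar^2}2\Delta+\sV$. The \emph{semiclassical spectrum} is
the sequence of the $E_N(\hbar)$, each taken modulo $O(\hbar^\infty)$. We use the
following theorem of Guillemin--Paul--Uribe \cite{GPU07}, in the form given in
\cite{CdV09}; Lemma~\ref{lem:local} reduces our wells to that setting.

\begin{quote}
\emph{The semiclassical spectrum of a well determines its frequencies up to
order. When these are rationally independent, the semiclassical spectrum and the
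QBNF determine each other.}
\end{quote}

Let $\cA_v$ be the set of real analytic wells on $\R^n$ with minimum at the
origin and quadratic part $\frac12\sum v_j^2q_j^2$. Give it either the
compact-open $C^\infty$ topology or the holomorphic-germ topology of
\cite[Appendix~A]{Wei26}.

\begin{theorem}\label{thm:spectral}
There is an open dense subset $\mathcal G_v\subset\cA_v$ with the following
property. If $\sV\in\mathcal G_v$, and $\sW$ is any real analytic well on $\R^n$
with the same semiclassical spectrum, then $\sW$ is the composition of $\sV$ with
a Euclidean isometry.
\end{theorem}

It is natural to hope that the QBNF determines \emph{every} $V\in\cV$ up to $G$.
This is false.

\begin{theorem}\label{thm:counter}
Let $n\ge3$. For every $v$ as above, there are $n-1$ real analytic wells with
frequencies $v$, defined on convex open subsets of $\R^n$, whose operators have
the same spectrum for every $\hbar>0$ and whose Taylor series at the minimum are
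pairwise non-isometric. In particular, there are convergent series $V,W\in\cV$
with $\cB(V)=\cB(W)$ and $W\notin GV$.
\end{theorem}

Thus the question of \cite{CdVG11} has a positive answer generically in every
dimension, and a negative answer for general Taylor series when $n\ge3$. We do
not know whether exceptions exist for $n=2$, or among wells that are analytic on
all of $\R^n$.

\subsection*{Idea of the proof and organization}

Section~\ref{sec:formal} studies the linearization $T_r$ of the $r$-th layer.
After a Gaussian average, $T_r$ becomes a vector of $2^n$ formal differential
operators. Its leading part is the $r$-th power of a cubic operator with constant
coefficients. For $n=2$, that operator and the corresponding filtration appear in
\cite[Lemmas~2.2 and~6.4]{Wei26}. Section~\ref{sec:defect} uses the leading parts
to show that $2^n$ layers leave a defect.

Section~\ref{sec:relations} shows that one more layer produces a relation
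$\sum P_rT_r=0$, where the $P_r$ are differential operators. A Vandermonde
argument shows that such a relation remembers the orbit $GV$.

Both halves of the proof then come from differentiating with respect to the
Taylor coefficients of a generic potential. In Section~\ref{sec:high} we
differentiate the relation. This gives new equations that determine all
coefficients of high degree from a finite jet. In Section~\ref{sec:initial} we
differentiate the identity $\cB(W)=\cB(V)$. This shows that a relation for $W$ is
also a relation for $V$, which determines the finite jet. The division into high
and low degrees follows \cite{Wei26}. Comparing tangent spaces at two preimages
of a generic point is an idea familiar from the identifiability of tensor
decompositions \cite{CO12}.

Section~\ref{sec:counter} proves Theorem~\ref{thm:counter}, using the solvable
potentials of Tremblay--Turbiner--Winternitz \cite{TTW09}. The appendix contains
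two elementary facts about wells.

\section{Formal normal form and its linearization}\label{sec:formal}

We work over an arbitrary field $k\supset\Q(v)$, and write $\cV(k)$ for the
series $V$ in \eqref{eq:H} with coefficients in $k$.

\subsection{The quantum Birkhoff normal form}

Put $t=\hbar^2$ and grade $k[[x,\xi,t]]$ by $\deg x_j=\deg\xi_j=1$, $\deg t=4$.
We write $O(m)$ for terms of degree at least $m$. The Moyal bracket is
\[
 D_AB=\frac i\hbar[A,B]_*=\sum_{r\ge0}\kappa_rt^r\{A,B\}_{2r+1},
 \qquad \kappa_r=\frac{(-1)^r}{4^r(2r+1)!},
\]
where $\{A,B\}_l$ is the restriction to the diagonal of
$(\partial_\xi\cdot\partial_{x'}-\partial_x\cdot\partial_{\xi'})^l
A(x,\xi)B(x',\xi')$. Set
\[
 LA=D_AH_2=\sum_jv_j(x_j\partial_{\xi_j}-\xi_j\partial_{x_j})A .
\]
By nonresonance, $\ker L=k[[\Omega,t]]$. Let $\Pi$ be the projection onto
$\ker L$ along the range of $L$. It is the average over the rotations of the
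planes $(x_j,\xi_j)$. Let $L^{-1}$ be the inverse of $L$ on $\ker\Pi$. Both maps
are defined over $\Q(v)$.

We recall the standard construction; see \cite{CVN08} and
\cite[Section~2 and Appendix~B]{Wei26}. Define recursively, for $m\ge3$,
\[
 N_m=[\exp(D_{S_3+\dots+S_{m-1}})H_V]_m,\qquad S_m=-L^{-1}(N_m-\Pi N_m),
\]
where $[\,\cdot\,]_m$ is the part of degree $m$. With $S=\sum S_m$ and
$U=U^V=\exp(D_S)$, one has $\cB(V)=UH_V\in\ker L$. We also use
\begin{equation}\label{eq:moyal}
 [D_A,D_B]=D_{D_AB},\qquad \Pi D_AC=0\quad\text{for }C\in\ker L .
\end{equation}
The second identity holds because $\Pi D_AC=D_{\Pi A}C$ and the elements of
$\ker L$ commute for the Moyal product.

Give $a_\alpha$ the degree $|\alpha|-2$. By the recursion, $S_m$ and the part of
$\cB$ of degree $m$ are homogeneous polynomials of degree $m-2$ in the
$a_\alpha$. Write $U=\sum_{s\ge0}U_s$, where $U_s$ raises the degree by $s$. Then
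$U_0=1$, and $U_s$ is a differential operator with polynomial coefficients which
is homogeneous of degree $s$ in the $a_\alpha$. For a series $F(x)$ put
$A_F=-L^{-1}(F-\Pi F)$. The part of $S$ that is linear in $V$ is $A_V$. Hence,
for $s\ge1$,
\begin{equation}\label{eq:Us}
 U_s=D_{A_{V_{s+2}}}+\bigl(\text{an operator depending only on }j^{s+1}V\bigr).
\end{equation}

\subsection{Gaussian averages and symbols}

Introduce variables $y_1,\dots,y_n$ of degree $2$, and define
\[
 \E A=\exp\Bigl(\frac12\sum_jy_j(\partial_{x_j}^2+\partial_{\xi_j}^2)\Bigr)A
 \,\Big|_{x=\xi=0}.
\]
This is the mean of $A$ when $x_j,\xi_j$ are independent centered Gaussians of
variance $y_j$. It preserves degrees, and it satisfies $\E\Pi=\E$ and
$\E\Omega^\beta=2^{|\beta|}\beta!\,y^\beta$. Thus the series
\[
 b_r(V)=\E B^{[2r]}(V)\in k[[y]]
\]
carries the same information as the layer $B^{[2r]}(V)$. Define the operators
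$T_r=T_r^V:k[[x]]\to k[[y]]$ by
\[
 \sum_{r\ge0}t^r\,T_rF=\E(UF),
\]
and write $\partial_\alpha=\partial/\partial a_\alpha$.

\begin{lemma}\label{lem:variation}
For $|\alpha|\ge3$ one has $\partial_\alpha b_r=T_rx^\alpha$. If $W=V+F+O(m+1)$,
with $F$ homogeneous of degree $m\ge3$, then
\begin{equation}\label{eq:taylor}
 b_r(W)=b_r(V)+T_r^V(W-V)+O(2m-2-4r).
\end{equation}
In particular, $b_0(W)=b_0(V)$ implies $\E F=0$.
\end{lemma}

\begin{proof}
This is the Hellmann--Feynman formula. By \eqref{eq:moyal},
\[
 (\partial_\alpha U)U^{-1}
 =\sum_{l\ge0}\frac{(\operatorname{ad}D_S)^l}{(l+1)!}\,D_{\partial_\alpha S}=D_C
\]
for some series $C$. Hence $\partial_\alpha\cB=Ux^\alpha+D_C\cB$, and $\E$
annihilates the last term. By homogeneity, the terms of $\cB(W)$ that are at
least quadratic in the coefficients of $W-V$ have degree at least $2(m-2)+2$.
This gives \eqref{eq:taylor}. Finally, $T_0(W-V)=\E F+O(m+1)$ and
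$2m-2\ge m+1$.
\end{proof}

We identify a continuous linear map $T:k[[x]]\to k[[y]]$ with its \emph{symbol}
\[
 T(e^{\lambda\cdot x})=\sum_\alpha\frac{\lambda^\alpha}{\alpha!}\,Tx^\alpha
 \in k[\lambda][[y]].
\]
Put $\psi=\frac12\sum y_j\lambda_j^2$ and
$y\lambda=(y_1\lambda_1,\dots,y_n\lambda_n)$. For a polynomial $A$,
\begin{equation}\label{eq:shift}
 \E\bigl(Ae^{\lambda\cdot x}\bigr)=e^\psi\,\E\bigl(A(x+y\lambda,\xi)\bigr).
\end{equation}
The map $F\mapsto y^\beta\E(\partial_x^\gamma F)$ has symbol
$y^\beta\lambda^\gamma e^\psi$, and it lowers degrees by $|\gamma|-2|\beta|$. We
will use two gradings of the monomial $y^\beta\lambda^\gamma$:
\[
 \text{its \emph{weight} }\ |\gamma|-2|\beta|,\qquad
 \text{its \emph{order} }\ |\gamma|-|\beta| .
\]

Let $\cS=k[y,\lambda]\,e^\psi$, and let $\bA=k\langle y,\partial_y\rangle$ be the
Weyl algebra. Both are graded by weight, with $\partial_{y_j}$ of weight $2$. Let
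$\overline\cS$ and $\overline\bA$ consist of the formal sums of homogeneous
elements with weights bounded above, and let $\wt$ denote the highest weight that
occurs. The algebra $\overline\bA$ acts on $\overline\cS$ by composition. By
\eqref{eq:shift}, $T_r\in\overline\cS$, and $U_s$ contributes the component of
$T_r$ of weight $4r-s$.

\begin{lemma}\label{lem:symbols}
\begin{enumerate}
\item[(a)] $\cS$ is a free $\bA$-module of rank $2^n$. In particular, $PT=0$ with
$P\in\bA$ and $T\in\cS$ implies $P=0$ or $T=0$.
\item[(b)] If $T\in\overline\cS$ annihilates all monomials of sufficiently large
degree, then $T=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda^2=(\lambda_1^2,\dots,\lambda_n^2)$. With all derivatives placed on
the right,
\begin{equation}\label{eq:action}
 p(y,\partial_y)\bigl(f(\lambda)e^\psi\bigr)=p(y,\lambda^2/2)\,f(\lambda)e^\psi .
\end{equation}
So the $\lambda^\nu e^\psi$ with $\nu\in\{0,1\}^n$ form a basis. Since $\bA$ is a
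domain, (a) follows. In (b), each homogeneous component $f(y,\lambda)e^\psi$ of
$T$ annihilates the same monomials, and is therefore a polynomial. As $e^\psi$ is
not a rational function, $f=0$.
\end{proof}

The maps $(x,\xi)\mapsto(\epsilon x,\epsilon\xi)$ preserve the brackets, $H_2$,
and $\E$. Hence
\begin{equation}\label{eq:equivariance}
 \cB(\epsilon V)=\cB(V),\qquad
 T_r^{\epsilon V}(y,\lambda)=T_r^V(y,\epsilon\lambda).
\end{equation}
If $V$ is $\Gamma$-invariant, then so is the symbol of $T_r^V$. In that case
$T_r^V$ annihilates every monomial that is not $\Gamma$-invariant.

\subsection{The second variation}

For a form $F(x)$ of degree $m\ge3$, define
\[
 Q_r(F)f=\kappa_r\,\E\{A_F,f\}_{2r+1},\qquad
 \sigma_r(F)=\kappa_r\bigl((\lambda\cdot\partial_\xi)^{2r+1}A_F\bigr)(y\lambda,0).
\]
The operator $Q_r(F)\in\cS$ is homogeneous of weight $4r+2-m$. By
\eqref{eq:shift}, the polynomial $e^{-\psi}Q_r(F)$ is $\sigma_r(F)$ plus terms of
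lower order. The polynomial $\sigma_r(F)$ is homogeneous of order $2r+1$ and of
degree $m-2r-1$ in the variables $y_j$. From \eqref{eq:Us} we obtain
\begin{equation}\label{eq:dT}
 \partial_\alpha T_r=Q_r(x^\alpha)+\bigl(\text{terms of weight}<4r+2-|\alpha|\bigr).
\end{equation}

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item[(a)] $Q_r(F)f=Q_r(f)F$ for all forms $F,f$ of degree at least $3$.
\item[(b)] Let $r\ge1$, and let $F\ne0$ be a form of degree $m\ge4r-1$ with
$\E F=0$. Then $\sigma_r(F)\ne0$, and hence $Q_r(F)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:variation} and \eqref{eq:Us}, $Q_r(x^\alpha)x^\beta$ is the
value of $\partial_\alpha\partial_\beta b_r$ at $V=0$. This proves (a).

In (b) we have $\Pi F=0$, so $LA_F=-F$. Let $A^{(i)}$ be the part of $A_F$ of
degree $i$ in $\xi$. Put $L_+=\sum v_j\xi_j\partial_{x_j}$ and
$L_-=\sum v_jx_j\partial_{\xi_j}$. Then
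\[
 L_-A^{(1)}=-F,\qquad L_-A^{(i+2)}=L_+A^{(i)}\quad(i\ge0).
\]
The operators $L_+$ and $\sum v_j^{-1}x_j\partial_{\xi_j}$ generate a copy of
$\mathfrak{sl}_2$, whose Cartan element is $\deg_\xi-\deg_x$. In a
finite-dimensional representation, a highest weight is nonnegative. Hence $L_+$
is injective on forms of bidegree $(m-i,i)$ in $(x,\xi)$ whenever $2i<m$.

Suppose that $A^{(2r+1)}=0$. Since $2(2r-1)<m$, we get successively
$A^{(2r-1)}=\dots=A^{(1)}=0$, and then $F=0$. So $A^{(2r+1)}\ne0$, and
$\sigma_r(F)=\kappa_r(2r+1)!\,A^{(2r+1)}(y\lambda,\lambda)\ne0$.
\end{proof}

\subsection{Exponential form of the linearized layers}

Let $\fm$ denote the ideal generated by $y_1,\dots,y_n$.

\begin{proposition}\label{prop:exp}
One has $\sum_rt^rT_r=\exp\bigl(\sum_rt^r\Phi_r\bigr)$, where
$\Phi_r\in k[\lambda][[y]]$ has order at most $2r+1$ and $\Phi_0\in\fm$. Let
$\phi_r$ be the part of $\Phi_r$ of order $2r+1$.
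\begin{enumerate}
\item[(a)] $\phi_0\equiv\psi\pmod{\fm^2}$.
\item[(b)] If $V-W=F+O(m+1)$, with $F$ homogeneous of degree $m\ge3$, then
\[
 \phi_0^V-\phi_0^W\in\fm^{m-1},\qquad
 \phi_1^V-\phi_1^W\equiv\sigma_1(F)\pmod{\fm^{m-2}} .
\]
\item[(c)] Let $c(\lambda)=\sigma_1(V_3)$, a cubic form in $\lambda$. Then
$T_r=\frac1{r!}c^re^\psi+(\text{terms of weight}<3r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend the order by giving $t$ order $-2$, and $x,\xi$ order $0$. Let $X$ be
either $D_S$ or $\frac12\sum y_j(\partial_{x_j}^2+\partial_{\xi_j}^2)$. In both
cases, $X$ is a sum of terms in which $l$ derivatives in $(x,\xi)$ are multiplied
by a coefficient of order at most $1-l$.

Let $\Theta_0\in k[\lambda][[x,\xi,t,y]]$ have no constant term and order at most
$1$. The series $\Theta_u=\log(e^{uX}e^{\Theta_0})$ has coefficients in
$k[\lambda,u]$ and satisfies
\[
 \partial_u\Theta_u=e^{-\Theta_u}Xe^{\Theta_u}.
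\]
A term of $X$ with $l$ derivatives contributes products of at most $l$
derivatives of $\Theta_u$ to the right side. By induction on the power of $u$,
the order of $\Theta_u$ is at most $1$. Start from $\Theta_0=\lambda\cdot x$,
apply this first to $D_S$ and then to the second operator, and put $x=\xi=0$.
This gives the first assertion.

Now assign to $t^ry^\beta\lambda^\gamma$ the degree $s=4r+2|\beta|-|\gamma|$. The
part of $e^{-\psi}\sum t^rT_r$ of degree $s$ is the contribution of $U_s$, and the
part of degree $0$ is $1$. So $\sum t^r\Phi_r-\psi$ contains only terms with
$s\ge1$. This proves (a), since $y_j\lambda^\gamma$ has $s=0$ when $|\gamma|=2$.

In (b), formula \eqref{eq:Us} shows that the series $e^{-\psi}\sum t^rT_r$ for $V$
and $W$ agree in degrees $s<m-2$, and differ by $e^{-\psi}\sum t^rQ_r(F)$ in
degree $m-2$. The same is then true of their logarithms. A monomial of
$t^r\phi_r$ has $s=2r-1+|\beta|$, and (b) follows.

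Taking $W=0$ and $m=3$ gives $\phi_1(0,\lambda)=c(\lambda)$. All terms of
$\Phi_0-\psi$ have negative weight. For $r\ge1$, a monomial of $\Phi_r$ has weight
at most $2r+1-|\beta|\le3r$, and the weight $3r$ is reached only by the monomials
of $c$, with $r=1$. Exponentiating gives (c).
\end{proof}

\begin{lemma}\label{lem:degree}
Suppose that the stabilizer of $V_3$ in $G$ has index $d$. Then
$1,c,\dots,c^{d-1}$ are linearly independent over $k[y,\lambda^2]$.
\end{lemma}

\begin{proof}
The map $V_3\mapsto c$ is linear and $G$-equivariant. It is injective by
Lemma~\ref{lem:Q}(b). So $c$ has $d$ distinct conjugates $c(\epsilon\lambda)$. A
polynomial over $k[y,\lambda^2]$ that vanishes at $c$ vanishes at all of them.
\end{proof}

\section{The defect left by the first $2^p$ layers}\label{sec:defect}

We first show that the number of layers cannot be reduced.

\begin{proof}[Proof of Theorem~\ref{thm:sym}(b)]
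Here $k=\R$. Put $d=2^p$. The stabilizer of $V_3$ is exactly $\Gamma$. For
$m\ge0$, consider the linear map
\[
 \Lambda_mF=\Bigl(\frac1{r!}\,\E\,c(\partial_x)^rF\Bigr)_{0\le r<d}
\]
from $\Gamma$-invariant forms of degree $m$ to $d$-tuples of polynomials in $y$,
homogeneous of degrees $m-3r$. Recall that $\deg y_j=2$.

Let $m\ge4$, and change a potential with cubic part $V_3$ by $F+O(m+1)$.
Integrate Lemma~\ref{lem:variation} along the segment and use
Proposition~\ref{prop:exp}(c). The terms of $b_r$ of degree less than $m-3r$ do
not change, and the term of degree $m-3r$ changes by the $r$-th entry of
$\Lambda_mF$.

Up to nonzero constants, the coordinates of $\Lambda_m$ are the functionals
$F\mapsto\partial_x^{2\beta}c(\partial_x)^rF(0)$ with $2|\beta|+3r=m$ and $r<d$.
The polynomials $\lambda^{2\beta}c^r$ are $\Gamma$-invariant, and they are
linearly independent by Lemma~\ref{lem:degree}. Hence $\Lambda_m$ is onto, and
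\[
 \sum_{m\ge0}\dim\ker\Lambda_m\;z^m
 =\frac{(1+z)^p-\sum_{r<d}z^{3r}}{(1-z^2)^n}.
\]
At $z=1$ the numerator vanishes, and its derivative is
$\frac d2\bigl(p-3(d-1)\bigr)\ne0$. Since $n\ge2$, the right side has a pole at
$z=1$. So $\ker\Lambda_m\ne0$ for infinitely many $m$.

Choose such an $m>\max(M,3)$ and a nonzero $F\in\ker\Lambda_m$. Starting from
$V+F$, use the surjectivity of $\Lambda_{m+1},\Lambda_{m+2},\dots$ to correct the
higher terms one at a time. This gives $W=V+F+O(m+1)$ in $\cV^\Gamma$ with
$b_r(W)=b_r(V)$ for $r<d$. If $W=\epsilon V$, then $\epsilon$ fixes $V_3$. Hence
$\epsilon\in\Gamma$ and $W=V$, which contradicts $F\ne0$.
\end{proof}

\section{Differential relations between the layers}\label{sec:relations}

Let $\cE_N$ be the space of formal operators
\[
 P=\sum_{2|\gamma|-|\beta|\le N}p_{\beta\gamma}\,y^\beta\partial_y^\gamma,
 \qquad p_{\beta\gamma}\in k,
\]
and let $\cE=\bigcup_N\cE_N$. A term of $P\in\cE_N$ has weight at most
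$N-|\beta|$. Thus $\cE\subset\overline\bA$ and $\wt P\le N$. The \emph{principal
symbol} of $P\in\cE_N$ is
$\sum_{2|\gamma|-|\beta|=N}p_{\beta\gamma}y^\beta\eta^\gamma\in k[\eta][[y]]$.

\begin{definition}
A \emph{relation of length $R$} for $V\in\cV(k)$ is a nonzero tuple
$(P_0,\dots,P_R)$ of elements of $\cE$ such that
\[
 \sum_{r=0}^RP_rT_r^V=0 .
\]
It is \emph{regular} if the maximum of $\wt P_r+3r$ is attained at $r=R$.
\end{definition}

By \eqref{eq:equivariance}, a relation for $V$ is a relation for every
$\epsilon V$. By Proposition~\ref{prop:exp}, we can write
\begin{equation}\label{eq:gr}
 T_r=e^{\Phi_0}g_r,\qquad g_r=\frac{\phi_1^r}{r!}+(\text{terms of order}<3r).
\end{equation}

\begin{proposition}\label{prop:exist}
Let $V\in\cV(k)$ be $\Gamma$-invariant, and put $d=[G:\Gamma]$.
\begin{enumerate}
\item[(a)] $V$ has a relation of length $d$.
\item[(b)] For every sufficiently large $R$, $V$ has a regular relation of
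length $R$.
\item[(c)] If the stabilizer of $V_3$ is exactly $\Gamma$, then every relation of
length $d$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Introduce a variable $h$, and set
\[
 \tilde\Phi=h\,\Phi_0(hy,\lambda/h),\qquad \tilde g_r=h^{3r}g_r(hy,\lambda/h).
\]
By the bounds on the orders, these lie in the space $\cM$ of $\Gamma$-invariant
elements of $k[[y,\lambda,h]]$. Let $\cR$ be the ring of formal power series in
$y,\eta,h$ whose only nonzero commutators of generators are $[\eta_j,y_j]=h$. Let
$y$ and $h$ act on $\cM$ by multiplication, and let $\eta_j$ act by
\[
 h\partial_{y_j}+(\partial_{y_j}\tilde\Phi).
\]
These operators satisfy the commutation relations of $\cR$.

Filter $\cR$ and $\cM$ by giving $y,\lambda,\eta,h$ the degrees $1,1,2,4$. Both
are complete. A monomial $y^\beta\lambda^\gamma$ of $\Phi_0$ contributes to
$\partial_{y_j}\tilde\Phi$ a term of degree $3+5|\beta|-3|\gamma|\ge2|\beta|$.
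With Proposition~\ref{prop:exp}(a), this shows that $\eta_j$ acts as
$\lambda_j^2/2$ plus an operator that raises the degree by at least $3$. Hence
$\cM$ is a filtered $\cR$-module.

The associated graded ring is the commutative polynomial ring $k[y,\eta,h]$. The
associated graded module is free, with basis the $d$ invariant monomials
$\lambda^\nu$, $\nu\in\{0,1\}^n$. Lifting generators by successive approximation,
we see that $\cR$ is left Noetherian and that $\cM$ is free of rank $d$.

Over a left Noetherian ring, any $d+1$ elements of a free module of rank $d$ are
linearly dependent \cite[\S1D]{Lam99}. Also, the increasing sequence of
submodules $\sum_{r<R}\cR\tilde g_r$ is eventually constant. So there is a
nontrivial identity
\begin{equation}\label{eq:tilde}
 \sum_{r=0}^R\tilde P_r\tilde g_r=0,\qquad\tilde P_r\in\cR,
\end{equation}
with $R=d$. For every large $R$, there is also one with $\tilde P_R=1$.

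Now use a second grading, in which $y,\lambda,\eta,h$ have the degrees
$-1,1,2,1$. The action respects it, and $\tilde g_r$ is homogeneous of degree
$3r$. Passing to a nonzero homogeneous component of \eqref{eq:tilde}, we may
assume that $\tilde P_r$ is homogeneous of degree $N-3r$. When $\tilde P_R=1$, we
take $N=3R$. Setting $h=1$ and $\eta=\partial_y$ turns $\tilde P_r$ into an
element $P_r\in\cE_{N-3r}$, which is nonzero if $\tilde P_r$ is. At $h=1$, the
action of $\eta_j$ is $e^{-\Phi_0}\partial_{y_j}e^{\Phi_0}$. Hence
\eqref{eq:tilde} becomes $\sum P_rT_r=0$. This proves (a). It also proves (b),
because there $P_R=1$ and $\wt P_r\le3(R-r)$.

For (c), let $N=\max(\wt P_r+3r)$, and let $p_r(y,\partial_y)$ be the component
of $P_r$ of weight $N-3r$. By Proposition~\ref{prop:exp}(c) and
\eqref{eq:action}, the component of weight $N$ of the relation reads
\[
 \sum_{r=0}^d\frac1{r!}\,p_r(y,\lambda^2/2)\,c^r=0 .
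\]
The $p_r$ are not all zero, so Lemma~\ref{lem:degree} gives $p_d\ne0$.
\end{proof}

\begin{proposition}\label{prop:vandermonde}
Let $V^0,\dots,V^R\in\cV(k)$ be distinct and have the same layer $B^{[0]}$. Then
they have no common relation of length $R$.
\end{proposition}

\begin{proof}
Suppose that $(P_r)$ is a common relation. Let $N$ be the least integer such that
$P_r\in\cE_{N-3r}$ for all $r$, and let $p_r(y,\eta)$ be the corresponding
principal symbols. Then
\[
 p(y,\eta,w)=\sum_{r=0}^R\frac{p_r(y,\eta)}{r!}\,w^r
\]
is a nonzero polynomial in $w$.

Let $V$ be one of the $V^i$. The operator
$e^{-\Phi_0}\partial_{y_j}e^{\Phi_0}=\partial_{y_j}+(\partial_{y_j}\Phi_0)$ is the
sum of multiplication by $\partial_{y_j}\phi_0$, which has order $2$, and an
operator that raises the order by at most $1$. By \eqref{eq:gr}, the part of
order $N$ of $e^{-\Phi_0}\sum P_rT_r=0$ is therefore
\begin{equation}\label{eq:char}
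 p\bigl(y,\partial_y\phi_0(y,\lambda),\phi_1(y,\lambda)\bigr)=0 .
\end{equation}

Let $\mu_1,\dots,\mu_n$ be new variables, and consider the equations
\[
 \partial_{y_j}\phi_0(y,\lambda)=\mu_j^2/2,\qquad j=1,\dots,n .
\]
Modulo $\fm$ they read $\lambda_j^2=\mu_j^2$, and the Jacobian at $\lambda=\mu$ is
invertible over $k(\mu)$. So they have a unique solution $\lambda=\ell^V$ with
entries in $k(\mu)[[y]]$ such that $\ell^V\equiv\mu\pmod\fm$. By \eqref{eq:char},
\[
 w^V=\phi_1^V(y,\ell^V)
\]
is a root of $p(y,\mu^2/2,w)$. This is a nonzero polynomial of degree at most $R$
over the domain $k(\mu)[[y]]$, and it does not depend on the choice of $V$.

Let $V\ne W$ be two of the potentials, and write $V-W=F+O(m+1)$ with $F\ne0$
homogeneous of degree $m$. By Proposition~\ref{prop:exp}(b), the equations for
$\ell^V$ and $\ell^W$ agree modulo $\fm^{m-2}$. Hence so do their solutions, and
\[
 w^V-w^W\equiv\sigma_1(F)(y,\mu)\pmod{\fm^{m-2}} .
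\]
The right side is homogeneous of degree $m-3$ in the $y_j$. Since $\E F=0$ by
Lemma~\ref{lem:variation}, it is nonzero by Lemma~\ref{lem:Q}(b). We have found
$R+1$ distinct roots, a contradiction.
\end{proof}

\section{Generic recovery of the coefficients of high degree}\label{sec:high}

Fix a subgroup $\Gamma\subset G$, an integer $K_0\ge3$, and a nonempty
irreducible real algebraic set $Y\subset J_{K_0}^\Gamma$. Put
\[
 \cV_Y=\{V\in\cV^\Gamma:\ j^{K_0}V\in Y\},\qquad
 I=\{\alpha:\ |\alpha|>K_0,\ x^\alpha\text{ is $\Gamma$-invariant}\}.
\]
The polynomial functions on $\cV_Y$ form the domain
$\cO=\R[Y][a_\alpha:\alpha\in I]$. Each of them depends on a finite jet. Let $k$
be the fraction field of $\cO$, and let $\bV\in\cV(k)$ be the \emph{generic
potential}, whose coefficients are the coordinate functions on $\cV_Y$. For
$\alpha\in I$, $\partial_\alpha$ is a derivation of $k$.

\begin{proposition}\label{prop:high}
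Suppose that $\bV$ has a regular relation of length $R\ge1$. Then there are an
integer $M$ and a nonzero $\Delta_1\in\cO$ with the following property. If
$V\in\cV_Y$, $\Delta_1(V)\ne0$, and $W\in\cV^\Gamma$ satisfies
\[
 j^MW=j^MV,\qquad b_r(W)=b_r(V)\quad(0\le r\le R),
\]
then $W=V$.
\end{proposition}

\begin{proof}
Let $(P_r)$ be the relation and put $N=\max(\wt P_r+3r)$. Let $P\ne0$ be the
component of $P_R$ of weight $N-3R$. After multiplying the relation by a nonzero
element of $\cO$, we may assume that $P$ has coefficients in $\cO$.

\emph{Step 1: differentiating the relation.}
Write $T_r=T_r^{\bV}$. For $\alpha\in I$, applying $\partial_\alpha$ gives
\[
 -\sum_{r=0}^R(\partial_\alpha P_r)T_r=\sum_{r=0}^RP_r\,\partial_\alpha T_r .
\]
By \eqref{eq:dT}, the $r$-th term on the right has weight at most
$N+r+2-|\alpha|$. Put $e_\alpha=N+R+2-|\alpha|$. The right side has weight at
most $e_\alpha$, and its component of that weight is $PQ_R(x^\alpha)$. On the
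left, only finitely many homogeneous components of the $\partial_\alpha P_r$
affect the weights $\ge e_\alpha$. Hence there are $C_{\alpha,r}\in\bA$ such that
\begin{equation}\label{eq:new}
 \sum_{r=0}^RC_{\alpha,r}T_r=PQ_R(x^\alpha)+(\text{terms of weight}<e_\alpha).
\end{equation}

\emph{Step 2: reduction to finitely many conditions.}
The coefficients of $P$ generate a Noetherian $\R$-algebra $\cO_0\subset\cO$. The
Weyl algebra over $\cO_0$ is left Noetherian, and $\cO_0[y,\lambda]e^\psi$ is a
finitely generated module over it. The $Q_R(x^\alpha)$ have real coefficients. So
the submodule generated by all the $PQ_R(x^\alpha)$, $\alpha\in I$, is generated
by those with $\alpha$ in a finite set $I_0\subset I$.

Let $\Delta_1$ be the product of a nonzero coefficient of $P$ and a common
denominator of the coefficients of the $C_{\alpha,r}$ with $\alpha\in I_0$.
Choose $M\ge4R$ so large that
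\begin{equation}\label{eq:M}
 M-2-4r-\wt C_{\alpha,r}>-e_\alpha\qquad(\alpha\in I_0,\ 0\le r\le R).
\end{equation}

\emph{Step 3: specialization.}
Let $V,W$ be as in the statement, and evaluate all coefficients at $V$. Then
$P(V)\ne0$, and \eqref{eq:new} holds at $V$ for $\alpha\in I_0$. Suppose that
$W-V=F+O(m+1)$, with $F\ne0$ homogeneous of degree $m>M$. By
Lemma~\ref{lem:variation},
\[
 \E F=0,\qquad T_r^V(W-V)=O(2m-2-4r)\quad(0\le r\le R).
\]
Apply $C_{\alpha,r}(V)$ and sum over $r$. By \eqref{eq:M}, the result has no term
of degree $m-e_\alpha$. By \eqref{eq:new}, that term equals
$P(V)Q_R(x^\alpha)F$. Thus
\[
 P(V)\,Q_R(x^\alpha)F=0
\]
for $\alpha\in I_0$. By Step~2, the same holds for all $\alpha\in I$. No
denominators enter here, since $\cO_0\subset\cO$.

By Lemma~\ref{lem:Q}(a), the operator $P(V)Q_R(F)$ annihilates $x^\alpha$ for all
$\alpha\in I$. Since $F$ is $\Gamma$-invariant, so is the symbol of this
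operator. Hence it also annihilates all non-invariant monomials.
Lemma~\ref{lem:symbols}(b) gives $P(V)Q_R(F)=0$, and Lemma~\ref{lem:symbols}(a)
gives $Q_R(F)=0$. As $m>4R$, this contradicts Lemma~\ref{lem:Q}(b).
\end{proof}

\section{Separation and determination of the initial jet}\label{sec:initial}

\subsection{Potentials with independent coefficients}

\begin{proposition}\label{prop:generic}
Let $\Q(v)\subset k_0\subset k'$ be fields, and let $V\in\cV(k')$ be
$\Gamma$-invariant. Suppose that, for some $K_0\ge2$, the coefficients of
$j^{K_0}V$ lie in $k_0$, and that the coefficients of $V$ at the invariant
monomials of degree greater than $K_0$ are algebraically independent over $k_0$.
If $W\in\cV(k')$ satisfies
\[
 b_r(W)=b_r(V)\qquad(0\le r\le|GW|),
\]
then $W\in GV$.
\end{proposition}

\begin{proof}
Put $R=|GW|$, the index of the stabilizer of $W$. By
Proposition~\ref{prop:exist}(a), $W$ has a relation $(P_r)$ of length $R$ over
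$k'$.

Let $x^\alpha$ be $\Gamma$-invariant with $|\alpha|>K_0$. By algebraic
independence, the field generated over $k_0$ by the coefficients of $V$ has a
$k_0$-derivation $\delta$ with $\delta V=x^\alpha$. Since the characteristic is
zero, $\delta$ extends to $k'$. Apply it to $b_r(V)=b_r(W)$.
Lemma~\ref{lem:variation} and the chain rule give
\[
 T_r^Vx^\alpha=T_r^W(\delta W)\qquad(0\le r\le R).
\]
Therefore $\sum P_rT_r^V$ annihilates $x^\alpha$. It also annihilates all
non-invariant monomials, so it vanishes by Lemma~\ref{lem:symbols}(b).

Thus $(P_r)$ is a common relation for $V$ and the $R$ elements of $GW$. All of
these have the same layer $B^{[0]}$. By Proposition~\ref{prop:vandermonde}, they
cannot be $R+1$ distinct potentials. Hence $V\in GW$.
\end{proof}

We return to the notation of Section~\ref{sec:high}, and put $d=[G:\Gamma]$.

\begin{proposition}\label{prop:low}
For every $M\ge3$ there is a nonzero $\Delta_2\in\cO$ with the following
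property. If $V\in\cV_Y$, $\Delta_2(V)\ne0$, and $W\in\cV^\Gamma$ satisfies
$b_r(W)=b_r(V)$ for $0\le r\le d$, then $j^M(\epsilon W)=j^MV$ for some
$\epsilon\in G$.
\end{proposition}

\begin{proof}
Let $\mathbf W=\sum w_\alpha x^\alpha$ be the $\Gamma$-invariant potential with
indeterminate coefficients. Let $\mathfrak I\subset\cO[w]$ be the ideal generated
by the coefficients of $b_r(\mathbf W)-b_r(\bV)$ for $0\le r\le d$. Put
\[
 \Xi=\prod_{\epsilon\in G}\ \sum_{3\le|\alpha|\le M}
 (\epsilon^\alpha w_\alpha-a_\alpha)^2 .
\]

Suppose that $\mathfrak I$ does not meet the multiplicative set
$\{f\,\Xi^l: f\in\cO\setminus\{0\},\ l\ge0\}$. Then some prime ideal
$\mathfrak p\supset\mathfrak I$ does not meet it either. The fraction field $k'$
of $\cO[w]/\mathfrak p$ contains $k$. The image $W\in\cV(k')$ of $\mathbf W$ has
the same first $d+1$ layers as $\bV$, and $|GW|\le d$. Also $W\notin G\bV$,
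because $\Xi\ne0$ in $k'$. This contradicts Proposition~\ref{prop:generic}, with
$k_0$ the fraction field of $\R[Y]$.

Hence $\Delta_2\,\Xi^l\in\mathfrak I$ for some nonzero $\Delta_2\in\cO$ and some
$l$. Evaluating at a real pair $(V,W)$ as in the statement gives $\Xi(V,W)=0$. So
one of the sums of squares vanishes.
\end{proof}

\subsection{Proof of the main theorems}

The two halves combine as follows.

\begin{proposition}\label{prop:core}
Suppose that $\bV$ has a regular relation of length $R\ge d$. Then there is a
nonzero $\Delta\in\cO$ with the following property. If $V\in\cV_Y$,
$\Delta(V)\ne0$, and $W\in\cV^\Gamma$ has the same first $R+1$ layers as $V$,
then $W\in GV$.
\end{proposition}

\begin{proof}
Take $M$ and $\Delta_1$ from Proposition~\ref{prop:high}. Take $\Delta_2$ from
Proposition~\ref{prop:low} for this $M$, and set $\Delta=\Delta_1\Delta_2$. Then
some $\epsilon W$ has the same $M$-jet as $V$. It also has the same first $R+1$
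layers, so $\epsilon W=V$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sym}]
Take $\Gamma=\Gamma_p$, $K_0=3$, and $Y=J_3^\Gamma$, so that $\cV_Y=\cV^\Gamma$.
The generic cubic $\bV_3$ contains $x_1^3,\dots,x_p^3$, so its stabilizer is
$\Gamma$. By Proposition~\ref{prop:exist}(a) and (c), $\bV$ has a regular
relation of length $2^p$. Proposition~\ref{prop:core} now gives
Theorem~\ref{thm:sym}(a). Part (b) was proved in Section~\ref{sec:defect}, and
its hypothesis holds on a Zariski open dense set of cubic jets.
Theorem~\ref{thm:main} is the case $p=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Let $Z_K$ be the Zariski closure of $j^K\Sigma$. For $K'\ge K$, let
$\pi:J_{K'}^\Gamma\to J_K^\Gamma$ be the projection. Since
$Z_{K'}\subset\pi^{-1}(Z_K)$, the codimension of $Z_K$ is nondecreasing in $K$.

Suppose that $Z_K\ne\varnothing$, and let $Y$ be one of its finitely many
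irreducible components. By Propositions~\ref{prop:exist}(b) and~\ref{prop:core},
there is a nonzero polynomial function $\Delta_Y$ on $\cV_Y$ that vanishes on
$\Sigma\cap\cV_Y$. Choose $K'\ge K$ so that all the $\Delta_Y$ depend only on the
$K'$-jet. Then $Z_{K'}$ lies in a finite union of proper algebraic subsets of the
irreducible sets $\pi^{-1}(Y)$. Its codimension is therefore larger than that of
$Z_K$. This proves (a).

Part (b) is Proposition~\ref{prop:generic} with $k_0=\Q(v)$, $k'=\R$, and
$K_0=2$, because $|GW|\le2^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
For $\sV\in\cA_v$, let $V\in\cV$ be its normalized Taylor series as in
\eqref{eq:H}. Let $\mathcal G_v$ be the set where $\Delta(j^KV)\ne0$, with
$\Delta$ from Theorem~\ref{thm:main}. It is open and dense by
Lemma~\ref{lem:dense}.

Suppose that $\sW$ has the same semiclassical spectrum as $\sV\in\mathcal G_v$.
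Then its frequencies are $v_1,\dots,v_n$, so after an isometry $\sW\in\cA_v$. The
two wells have the same QBNF. By Theorem~\ref{thm:main}, their Taylor series
agree after a change of signs of the coordinates. By analyticity, so do the wells
themselves.
\end{proof}

\section{Non-isometric isospectral wells}\label{sec:counter}

The building block is a planar potential of Tremblay--Turbiner--Winternitz
\cite{TTW09}, whose spectrum is known explicitly. That spectrum is the spectrum of
a harmonic oscillator, shifted by a function of $\hbar$. We observe that the shift
depends on the angular frequency only. The radial frequency can therefore be
exchanged with that of a separate harmonic oscillator.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Label the frequencies so that $v_n$ is the largest. For $1\le i<n$, put
$\tau=2v_n/v_i>2$ and write $(q_i,q_n)=(\rho\cos\theta,\rho\sin\theta)$. On the
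convex open set $\{\rho>0,\ |\theta|<\pi/(2\tau)\}\subset\R^n$, define
\[
 \sV_i(q)=\frac{v_i^2\rho^2}{8}+\frac{\tau^2}{2\rho^2\cos^2(\tau\theta)}-v_n
 +\frac12\sum_{j\ne i,n}v_j^2q_j^2 .
\]
This function is real analytic, and it tends to $+\infty$ at the boundary and at
infinity. By the inequality of arithmetic and geometric means, $\sV_i\ge0$.
Equality holds only at the point where $\theta=0$, $\rho^2=2\tau/v_i$, and $q_j=0$
for $j\ne i,n$. The Hessian at this point is diagonal, and
\[
 \partial_{q_i}^2\sV_i=\frac{v_i^2}4+\frac{3\tau^2}{\rho^4}=v_i^2,\qquad
 \partial_{q_n}^2\sV_i=\frac{\tau^4}{\rho^4}=v_n^2 .
\]
So $\sV_i$ is a well with frequencies $v$.

To find the spectrum, separate variables. Let $s>1$ solve $\hbar^2s(s-1)=1$, so
that
\[
 \hbar s=\frac\hbar2+\sqrt{1+\frac{\hbar^2}4}.
\]
The angular operator $-\hbar^2\partial_\theta^2+\tau^2/\cos^2(\tau\theta)$ has the
eigenfunctions $\cos^s(\tau\theta)\,C_m^{(s)}(\sin\tau\theta)$ for $m\ge0$, where
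$C_m^{(s)}$ is the Gegenbauer polynomial. The eigenvalues are $\hbar^2\nu^2$, with
$\nu=\tau(m+s)$. The radial operator
\[
 -\frac{\hbar^2}2\Bigl(\partial_\rho^2+\frac1\rho\partial_\rho
 -\frac{\nu^2}{\rho^2}\Bigr)+\frac{v_i^2\rho^2}8
\]
has the eigenfunctions
$\rho^\nu L_l^{(\nu)}(v_i\rho^2/2\hbar)\,e^{-v_i\rho^2/4\hbar}$ for $l\ge0$, where
$L_l^{(\nu)}$ is the Laguerre polynomial. The eigenvalues are
\[
 \frac{\hbar v_i}2(2l+1+\nu)=\hbar v_i\Bigl(l+\frac12\Bigr)+\hbar v_n(m+s).
\]
Multiply these functions by Hermite functions in the remaining variables. The
products vanish at the boundary, have finite energy, and form a complete
orthogonal system. Hence the spectrum of the Friedrichs extension consists of the
numbers
\[
 \hbar\sum_{j=1}^nv_j\Bigl(m_j+\frac12\Bigr)
 +v_n\Bigl(\sqrt{1+\frac{\hbar^2}4}-1\Bigr),
 \qquad m_1,\dots,m_n\in\mathbb Z_{\ge0}.
\]
This does not depend on $i$. In particular, the wells $\sV_i$ all have the same
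QBNF.

Translate the minima to the origin. An isometry between two of the Taylor series
preserves their common Hessian, which has distinct eigenvalues. It therefore
belongs to $G$. But at the minimum,
$\partial_{q_i}^3\sV_i=-12\tau^2/\rho^5\ne0$, whereas $\partial_{q_i}^3\sV_j=0$
for $j\ne i$. So no such isometry exists.
\end{proof}

\begin{remark}
All the $\sV_i$ are even in $q_n$. Thus for $n\ge3$, genericity cannot be dropped
even under a $\mathbb Z_2$-symmetry.
\end{remark}

\appendix

\section{Localization and genericity of wells}

The first lemma is standard; see \cite{HS84} for much sharper estimates. It
allows any well to be replaced by a well on $\R^n$ that is constant outside a
compact set.

\begin{lemma}\label{lem:local}
Two wells that agree near their common minimum have the same semiclassical
spectrum.
\end{lemma}

\begin{proof}
Test functions give $E_N(\hbar)=O(\hbar)$ for fixed $N$. Let $u$ be a normalized
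real eigenfunction with eigenvalue $E=O(\hbar)$. Let $\chi$ be a smooth function
that vanishes near the minimum and equals $1$ outside a small ball. Then
\[
 \frac{\hbar^2}2\|\nabla(\chi u)\|^2+\int(\sV-E)\chi^2u^2
 =\frac{\hbar^2}2\int|\nabla\chi|^2u^2 .
\]
On the support of $\chi$, the function $\sV-E$ has a positive lower bound for
small $\hbar$. Iterating with nested cutoffs shows that $\chi u=O(\hbar^\infty)$
in the form norm. Use the functions $(1-\chi)u$, for the first $N$ eigenfunctions
of either operator, in the min--max principle for the other. This shows that the
$N$-th eigenvalues differ by $O(\hbar^\infty)$.
\end{proof}

The second lemma uses a perturbation of the kind employed in
\cite[Appendix~A]{Wei26}.

\begin{lemma}\label{lem:dense}
If $\Delta$ is a nonzero polynomial on $J_K$, then the condition
$\Delta(j^KV)\ne0$ defines an open dense subset of $\cA_v$.
\end{lemma}

\begin{proof}
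In both topologies the derivatives at the origin are continuous, and so is every
linear map from a finite-dimensional space into the analytic functions. Openness
follows from the first fact.

For density, let $\sV\in\cA_v$. Then $\sV\ge c_0\min(|q|^2,1)$ for some $c_0>0$.
Let $f$ range over the polynomials with terms of degrees $3,\dots,K$. For small
$f$ we have $|e^{-|q|^2}f|\le\sV/2$, and hence $\sV+e^{-|q|^2}f\in\cA_v$. The map
sending $f$ to the normalized $K$-jet of this well is an affine isomorphism onto
$J_K$. So $\Delta$ is nonzero at this jet for almost every small $f$.
\end{proof}

\end{document}
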